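\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{intromain}{Theorem \ref{main}}
\newtheorem*{introgood}{Theorem \ref{good}}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ko}{\mathcal O}
\newcommand{\kx}{\mathcal X}
\newcommand{\ky}{\mathcal Y}
\newcommand{\km}{\mathcal M}
\newcommand{\kp}{\mathcal P}
\newcommand{\kr}{\mathcal R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
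\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Imag}{Im}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title[Deformations and degenerations of nilmanifolds]{Deformations in the large and singular degenerations of complex nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If one fibre of a proper flat family of normal complex spaces over a connected base is a nilmanifold with left-invariant complex structure, then so is every fibre. The same holds for modifications of such nilmanifolds. For degenerations with arbitrary singularities we prove a nilpotent orbit theorem and a good reduction criterion of N\'eron--Ogg--Shafarevich type. No condition on the Lie algebra and no K\"ahler hypothesis is needed.
\end{abstract}

\maketitle
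\tableofcontents

\section*{Introduction}

Which compact complex spaces can occur in a connected family together with a given compact complex manifold? Kuranishi's theory describes the nearby fibres, but it says little about distant fibres or about singular limits.

We study this question for \emph{complex nilmanifolds}: quotients $\Gamma\backslash G$ of a simply connected nilpotent real Lie group by a lattice, with a left-invariant complex structure. If $\g$ is the Lie algebra of $G$, we say that the nilmanifold has type $(\g,\Gamma)$.

Catanese proved that a deformation in the large of a complex torus is a complex torus, and he and Frediani treated certain principal torus bundles \cite{Cat04,CF06}. Rollenske \cite{Rol09a} showed that the complex nilmanifolds of type $(\g,\Gamma)$ are closed under deformation in the large under two hypotheses: $\g$ has a stable torus bundle series, and the fibres of the resulting map to a torus form a good fibre class. He asked for the simplest nilmanifold for which the conclusion fails. Stable torus bundle series have since been found on almost abelian Lie algebras \cite{AABRW}, and Teichm\"uller spaces of left-invariant structures are studied in \cite{Weh26}. Small deformations are now understood in general. Hasegawa, Sillari and Tomassini \cite{HST26} proved that invariant forms compute the Dolbeault cohomology, which by \cite{Rol09b} implies that small deformations stay left-invariant.

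These results concern smooth families. We remove both of Rollenske's hypotheses and also the assumption that the family is smooth, which becomes part of the conclusion.

\begin{intromain}
Let $f:\kx\to B$ be a proper flat holomorphic map with normal fibres, where $B$ is a connected complex space.
\begin{enumerate}
\item If one fibre is a complex nilmanifold of type $(\g,\Gamma)$, then $f$ is smooth and every fibre is a complex nilmanifold of type $(\g,\Gamma)$.
\item If one fibre is a modification of a complex nilmanifold of type $(\g,\Gamma)$, then so is every fibre.
\end{enumerate}
\end{intromain}

The hypothesis on the fibres is sharp in the sense that neither of Serre's conditions $R_1$ and $S_2$ can be omitted (Example \ref{serre}).

For worse singularities one can still ask whether the singular fibre can be replaced by a nilmanifold. Say that a smooth family of complex nilmanifolds over the punctured disc $\Delta^*$ has \emph{good reduction} if it is the restriction of a smooth family of complex nilmanifolds over the disc $\Delta$. The following is an analogue of the criterion of N\'eron--Ogg--Shafarevich for abelian varieties \cite{ST68}.

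\begin{introgood}
Let $f:\kx\to\Delta$ be a proper holomorphic map whose restriction $\kx^*\to\Delta^*$ is a smooth family of $n$-dimensional complex nilmanifolds $X_t$ of type $(\g,\Gamma)$.
\begin{enumerate}
\item $\kx^*$ has good reduction if and only if its monodromy in $\Out(\Gamma)$ is trivial.
\item $\kx^*$ has good reduction after a finite base change if and only if its monodromy on $H^n(X_t,\Q)$ has finite order.
\item Suppose that $\kx$ is a connected manifold and $X_0$ is a reduced simple normal crossing divisor. Then $\kx^*$ has good reduction if and only if some component of $X_0$ carries a non-zero holomorphic $n$-form.
\item Suppose that $\kx$ is normal and connected. Then $\kx$ is a modification, over $\Delta$, of a smooth family of complex nilmanifolds if and only if $\pi_1(X_t)\to\pi_1(\kx)$ is bijective for $t\ne0$.
\end{enumerate}
\end{introgood}

In contrast with the projective case, the conditions in (i) and (iv) are not equivalent for semistable degenerations of tori (Example \ref{hopf}). Also, $H^n$ cannot be replaced by $H^1$ in (ii) (Example \ref{kodaira}).

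Both theorems rest on Theorem \ref{orbit}, an analogue of Schmid's nilpotent orbit theorem \cite{Sch73}. We have neither a polarisation nor a fibration in tori. Instead, in Section \ref{prelim} we regard a left-invariant complex structure as a reduction of the structure group of a flat unipotent bundle. In Section \ref{degen} we extend this reduction over the central fibre; this is a non-abelian version of Catanese's passage to the limit with closed $1$-forms. The fundamental class of $\Gamma$ then bounds the volume of the fibres from below, and this prevents the complex structure from collapsing. Section \ref{normal} shows that normal singularities do not affect the fundamental group, by the method of Greuel and Steenbrink \cite{GS83}. The two theorems are deduced in Section \ref{appl}.

For infinite monodromy our results give only necessary conditions for a family over $\Delta^*$ to have a proper extension over $\Delta$. We do not determine all such families; see Remark \ref{converse}.

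\section{Complex nilmanifolds and unipotent principal bundles}\label{prelim}

Throughout, $G$ is a simply connected nilpotent Lie group of dimension $2n$, with Lie algebra $\g$, lattice $\Gamma$ and complexification $G_\C$. Subgroups of $G_\C$ are connected and complex, and a \emph{character} is a holomorphic homomorphism to $(\C,+)$. A \emph{modification} is a proper bimeromorphic holomorphic map between connected normal spaces; we use the word also for its source. The disc $\Delta$ has coordinate $t$ and is shrunk whenever convenient. For a space over $\Delta$, a star denotes the part over $\Delta^*$.

\subsection{Complex structures as subalgebras}

A \textbf{complex structure} on $\g$ is a subalgebra $\q\subset\g_\C$ with $\g_\C=\q\oplus\bar\q$. It is the space of $(0,1)$-vectors of a left-invariant complex structure on $G$. Put $Q=\exp\q$. By \cite[Sections 2 and 3]{HRSTW}, the natural map $G\to G_\C/Q$ is biholomorphic and $G_\C/Q\cong\C^n$. So the complex nilmanifolds of type $(\g,\Gamma)$ are the manifolds
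\[M_\q=\Gamma\backslash G_\C/Q.\]
If $\q$ depends holomorphically on a point of a manifold $S$, the same quotient of $G_\C\times S$ is a smooth proper family $\km_\q\to S$.

We regard elements of $\Lambda^\bullet\g_\C^*$ as invariant forms on $\Gamma\backslash G$, and also as holomorphic forms on the homotopy equivalent manifold $\Gamma\backslash G_\C$. They compute the de Rham cohomology \cite{Nom54}. Since $\g$ is unimodular, all elements of $\Lambda^{2n-1}\g_\C^*$ are closed.

Let $\h\subset\g_\C$ be any subalgebra of dimension $n$, and let $\omega$ generate $\Lambda^n\Ann(\h)$. The group $H=\exp\h$ acts unipotently on $\g_\C/\h$. Hence $\omega$ is the pull-back of an invariant holomorphic volume form on $G_\C/H$, and $d\omega=0$. The subalgebra $\h$ is a complex structure if and only if $\omega\wedge\bar\omega\ne0$. In particular complex nilmanifolds have trivial canonical bundle, so a modification between two of them is an isomorphism.

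\subsection{Modifications and small deformations}

\begin{lem}\label{modif}
Let $\mu:X\to M$ be a modification of a manifold. Then $\mu_*\ko_X=\ko_M$, $R^1\mu_*\ko_X=0$, and $\mu$ induces an isomorphism of fundamental groups.
\end{lem}
\begin{proof}
Let $\nu:X'\to X$ be a resolution. The assertions are standard for $\mu\nu$. As $X$ is normal, $\nu$ is surjective on fundamental groups and $\nu_*\ko_{X'}=\ko_X$. The Leray sequence then embeds $R^1\mu_*\ko_X$ in $R^1(\mu\nu)_*\ko_{X'}$.
\end{proof}

A compact manifold $X$ which is bimeromorphic to $M_\q$ is a modification of it. Indeed, resolve the map by a modification $X'\to X$. Over a ball in $X$ the map $X'\to M_\q$ lifts to $\C^n$, so it descends to $X$.

We need two results on small deformations.

\begin{theo}[{\cite[Theorem 1.2]{HST26}}, based on {\cite[Theorem 2.6]{Rol09b}}]\label{small}
Every sufficiently small deformation of a complex nilmanifold of type $(\g,\Gamma)$ is a complex nilmanifold of type $(\g,\Gamma)$.
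\end{theo}

\begin{prop}[{\cite[Proposition 11.4]{KM92}}]\label{blowdown}
Let $\mu:X\to M$ be a morphism of connected compact complex spaces with $\mu_*\ko_X=\ko_M$ and $R^1\mu_*\ko_X=0$. Then $\mu$ extends to a morphism from the Kuranishi family of $X$ to that of $M$, compatible with a map of the base spaces.
\end{prop}

\begin{cor}\label{open}
Let $\kx\to B$ be proper and flat with normal fibres. The set of $b\in B$ for which $X_b$ is a complex nilmanifold of type $(\g,\Gamma)$ is open. So is the set for which $X_b$ is a modification of one.
\end{cor}
\begin{proof}
A proper flat map is smooth near a smooth fibre, so the first claim is Theorem \ref{small}.

Let $\mu:X_{b_0}\to M$ be a modification of a complex nilmanifold. Near $b_0$ the results above extend $\mu$ to a map $\kx\to\km$ over $B$, where $\km$ is a smooth family of complex nilmanifolds. Choose a point of $M$ near which $\mu$ is an isomorphism. By the inverse function theorem and properness, $\kx\to\km$ is an isomorphism over a neighbourhood of this point. For $b$ near $b_0$ the normal space $X_b$ is connected, by semicontinuity of $h^0(\ko)$. Hence $X_b\to M_b$ is a modification.
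\end{proof}

Theorem \ref{small} and Proposition \ref{blowdown} are used nowhere else.

\subsection{Minimal reductions}

Let $X$ be a connected compact complex manifold and $P\to X$ a holomorphic principal $G_\C$-bundle. Let $R\subset P$ be a holomorphic reduction to a subgroup $H$. Applying a character $\chi$ of $H$ to the transition functions of $R$ gives a class $c_R(\chi)\in H^1(X,\ko_X)$. It vanishes if and only if there is a holomorphic function $u$ on $R$ with
\begin{equation}\label{additive}
u(rh)=u(r)+\chi(h)\qquad(r\in R,\ h\in H).
\end{equation}

\begin{defin}
The reduction $R$ is \textbf{minimal} if $c_R:\Hom(H,\C)\to H^1(X,\ko_X)$ is injective.
\end{defin}

For $g\in G_\C$ the translate $Rg$ is a reduction to $g^{-1}Hg$, and it is minimal if $R$ is. The following uniqueness statement is familiar from Nori's theory of unipotent bundles \cite{Nor82}.

\begin{lem}\label{unique}
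If $R\subset P$ is a minimal reduction and $R'\subset P$ is any reduction, then $Rg\subset R'$ for some $g\in G_\C$. In particular, the structure groups of two minimal reductions are conjugate.
\end{lem}
\begin{proof}
Let $H$ and $H'$ be the structure groups. By nilpotency there is a chain $G_\C=H_0\supset\dots\supset H_k=H'$ in which $H_{j+1}$ is the kernel of a non-zero character $\chi_j$ of $H_j$. Put $R_j=R'H_j$. Suppose that, after a translation, $R\subset R_j$, so that $H\subset H_j$.

The formula $u(r'h)=\chi_j(h)$, for $r'\in R'$ and $h\in H_j$, defines a holomorphic function on $R_j$ with zero set $R_{j+1}$. Its restriction to $R$ satisfies \eqref{additive} for $\chi_j|_H$, so $\chi_j|_H=0$ by minimality. Then $u|_R$ descends to $X$ and is constant, say equal to $\chi_j(g)$ with $g\in H_j$. Thus $Rg^{-1}\subset R_{j+1}$, and we conclude by induction.
\end{proof}

Now let $\pi_1(X)=\Gamma$ and consider the flat bundle $P=\Gamma\backslash(\tilde X\times G_\C)$. Its reductions to $H$ correspond to $\Gamma$-equivariant holomorphic maps $F:\tilde X\to G_\C/H$, via $R=\{[x,g]\mid gH=F(x)\}$.

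\begin{lem}\label{dimension}
If the manifold $X$ is a modification of a complex nilmanifold of type $(\g,\Gamma)$, then the structure group of every minimal reduction of $P$ has dimension $n$.
\end{lem}
\begin{proof}
Automorphisms of $\Gamma$ extend to $G$. So we may write the modification as $X\to M_\q$ in such a way that it lifts to an equivariant map $\tilde X\to G_\C/Q$. By Lemma \ref{unique} it suffices to show that the corresponding reduction $R$ is minimal.

The bundle $R$ is the pull-back of $\Gamma\backslash G_\C\to M_\q$, so it is a modification of $\Gamma\backslash G_\C$. A function $u$ satisfying \eqref{additive} therefore descends to $\Gamma\backslash G_\C$. For $Z=Z_1+iZ_2\in\q$ with $Z_1,Z_2\in\g$, holomorphy gives $Z_1u+iZ_2u=\chi(\exp Z)$. The left-hand side has mean value zero on $\Gamma\backslash G$, so $\chi=0$.
\end{proof}

\subsection{Examples and counterexamples}

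\begin{exam}\label{serre}
Elliptic curves degenerate to a nodal cubic. So the condition $S_2$ alone is not enough in Theorem \ref{main}.

The classical cone construction shows that $R_1$ is not enough either. Let $A\subset\mathbb P^r$ be a projectively normal abelian variety of dimension $n\ge2$, with $A\cap\{x_0=0\}$ smooth. Let $C\subset\mathbb P^{r+1}$ be the cone over $A$, and let $w$ be the additional coordinate. The family $\{x_0=tw\}\subset C\times\Delta$ is flat, and its fibres over $\Delta^*$ are isomorphic to $A$. The central fibre is a generically reduced Cartier divisor on a normal variety, hence reduced. It is an irreducible cone whose only singular point is the vertex.
\end{exam}

\begin{exam}\label{hopf}
Let $E$ be an elliptic curve and let $S$ be the blow-up of $E\times\Delta$ at a point of $E\times\{0\}$, with exceptional curve $C$. Let $\kx$ be the quotient by $2^\Z$ of the complement of the zero section in $\ko_S(C)$. Over $\Delta^*$ this is the product family with fibre $E\times\C^*/2^\Z$. The central fibre is reduced, and it is the union of a Kodaira surface over $E$ and a Hopf surface over $C$. The unit circle of $\C^*$ is contractible in the Hopf surface, so $\pi_1(X_t)\to\pi_1(\kx)$ is not injective. Thus $\kx^*$ has good reduction, but $\kx$ is not bimeromorphic over $\Delta$ to a smooth family. Hopf surfaces are a known feature of non-K\"ahler degenerations; compare \cite{Nis88}.
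\end{exam}

\begin{exam}\label{kodaira}
Let $L^\times\to E$ be a principal $\C^*$-bundle of degree one. The Kodaira surfaces $L^\times/t^\Z$ fit into a proper family over $\Delta$, namely the bundle associated with $L^\times$ whose fibre is the Tate curve. Here $\Gamma=\pi_1(L^\times)\times\Z$. The monodromy fixes the first factor and multiplies a generator of the second by the class of the unit circle, which is a central commutator. So it is trivial on $H^1$ but has infinite order in $\Out(\Gamma)$.
\end{exam}

\begin{exam}
The lattices $\{(a,\bar a+tb)\mid a,b\in\Z[i]\}\subset\C^2$ define a family of tori over $\Delta^*$ with trivial monodromy. The spaces of $(1,0)$-forms converge to the span of $da$ and $d\bar a$, which does not define a complex structure. So the family does not have good reduction, and the existence of a proper extension is essential in Theorem \ref{good}.
\end{exam}

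\section{Degenerations and nilpotent orbits}\label{degen}

\subsection{Definitions and results}

\begin{defin}
A \textbf{degeneration of type $(\g,\Gamma)$} is a proper holomorphic map $f:\ky\to\Delta$ from a connected manifold with the following properties. It is a submersion over $\Delta^*$, the divisor $Y_0=\sum m_iD_i$ has simple normal crossing support, and for some sequence $t_\nu\to0$ in $\Delta^*$ the fibres $Y_{t_\nu}$ are modifications of complex nilmanifolds of type $(\g,\Gamma)$.
\end{defin}

All fibres of $f$ are then connected. With $\Pi=\pi_1(\ky^*)$ we have an exact sequence
\[1\longrightarrow\Gamma\longrightarrow\Pi\xrightarrow{\ \deg\ }\Z\longrightarrow0.\]
The \textbf{monodromy} is the class in $\Out(\Gamma)$ of conjugation by an element of degree one. We call it \textbf{unipotent} if it is unipotent on $H_1(\Gamma,\R)=\g/[\g,\g]$. If $m$ is a common multiple of the $m_i$, then the $m$-th power of the monodromy is unipotent. This is the monodromy theorem \cite{Cle69}. It needs no K\"ahler hypothesis, since this power acts trivially on the cohomology of all local Milnor fibres.

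Assume that the monodromy is unipotent. Then $\Pi$ acts unipotently on $\g$, so $\Pi$ is a lattice in a simply connected nilpotent group $\hat G=G\rtimes\R$, with Lie algebra $\hat\g$. The degree extends to a character of $\hat G_\C$ with kernel $G_\C$. Fix any element $e^N\in\Pi$ of degree one, with $N\in\hat\g$. Let $\HH$ be the half-plane covering $\Delta^*$, with $t=e^{2\pi is}$, and put $y=\Imag s$.

\begin{theo}\label{orbit}
Let $f:\ky\to\Delta$ be a degeneration of type $(\g,\Gamma)$ with unipotent monodromy. After shrinking $\Delta$, there is a holomorphic family $(\h(t))_{t\in\Delta}$ of $n$-dimensional subalgebras of $\g_\C$ with the following properties.
\begin{enumerate}
\item For every $s\in\HH$ the subalgebra $\q(s)=e^{s\ad N}\h(e^{2\pi is})$ is a complex structure. There is a holomorphic map $\Phi:\ky^*\times_{\Delta^*}\HH\to\km_\q$ over $\HH$ which is a modification on each fibre and induces the identity of $\Gamma$.
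\item The subalgebra $e^{s\ad N}\h(0)$ is a complex structure for $\Imag s\gg0$.
\item If $N$ is central in $\hat\g$, then all $\h(t)$ are complex structures and $\Phi$ descends to a map $\ky^*\to\km_\h$. If moreover the meridian of each $D_i$ equals $e^{m_iN}$ in $\Pi$, this map extends holomorphically to $\ky$.
\end{enumerate}
\end{theo}

The proof is given in the next subsection. We first record the consequence needed for the Main Theorem.

\begin{cor}\label{contract}
Let $\kx\to\Delta$ be proper, with $\kx$ normal, and let $\sigma:\ky\to\kx$ be a resolution which is a degeneration of type $(\g,\Gamma)$. Suppose that $\Gamma\to\pi_1(\kx)$ has a left inverse. Then, after shrinking $\Delta$, there is a modification $\kx\to\km$ over $\Delta$, where $\km$ is a smooth family of complex nilmanifolds of type $(\g,\Gamma)$.
\end{cor}
\begin{proof}
The left inverse gives a retraction $\rho:\Pi\to\Gamma$ which factors through $\pi_1(\kx)$. So $(\rho,\deg)$ identifies $\Pi$ with $\Gamma\times\Z$. Let $e^N$ be the element of degree one in $\ker\rho$; it is central. The meridian of $D_i$ lies in $\ker\rho$ and has degree $m_i$, so it equals $e^{m_iN}$. Theorem \ref{orbit} gives a modification $\Phi:\ky\to\km_\h$.

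The induced map $\Pi\to\pi_1(\km_\h)=\Gamma$ is the identity on $\Gamma$. It kills $e^{m_iN}$, hence also $e^N$ because $\Gamma$ is torsion-free. So it equals $\rho$. Since $\Pi\to\pi_1(\ky)$ is onto, $\Phi_*$ factors through $\pi_1(\kx)$. Hence, over a simply connected open subset of $\kx$, the map $\Phi$ lifts to the universal cover of $\km_\h$. The fibres of this cover over $\Delta$ are copies of $\C^n$. Therefore $\Phi$ is constant on the compact connected fibres of $\sigma$, and it descends to the normal space $\kx$.
\end{proof}

\subsection{Proof of Theorem \ref{orbit}}\label{prooforbit}

The first lemma is a form of an argument of Greuel and Steenbrink \cite{GS83}. Here we need only the case $S=\Delta$; the general case is used in Section \ref{normal}.

\begin{lem}\label{torsionfree}
Let $S\to\Delta$ be proper and flat with connected normal fibres. Let $\sigma:\ky\to S$ be a proper surjective map with connected fibres from a connected manifold. Then multiplication by $t$ is injective on $R^1\sigma_*\ko_\ky$.
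\end{lem}
\begin{proof}
Make the base change $t=\tau^m$, where $m$ is a common multiple of the multiplicities of the central fibre of $\ky$. The pull-back $S'$ of $S$ is normal, being flat with normal fibres over a disc, and its central fibre is $S_0$. Let $\ky'$ be the normalisation of the pull-back of $\ky$, with induced map $\sigma':\ky'\to S'$.

By the choice of $m$ the Cartier divisor $Y_0'=\{\tau=0\}$ is generically reduced. It is therefore reduced, as $\ky'$ is normal. The space $\ky'$ is irreducible and the fibres of $\sigma'$ over $\tau\ne0$ are connected. By Stein factorisation and the normality of $S'$, all fibres of $\sigma'$ are connected.

A local section of $\sigma'_*\ko_{Y_0'}$ is thus constant on the fibres and descends to a continuous function on an open subset of $S_0$. Its graph is analytic by the proper mapping theorem, so the function is holomorphic because $S_0$ is normal. It follows that $\sigma'_*\ko_{\ky'}\to\sigma'_*\ko_{Y_0'}$ is surjective. By the long exact sequence of
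\[0\longrightarrow\ko_{\ky'}\xrightarrow{\ \tau\ }\ko_{\ky'}\longrightarrow\ko_{Y_0'}\longrightarrow0,\]
multiplication by $\tau$, and hence by $t$, is injective on $R^1\sigma'_*\ko_{\ky'}$. Finally, the trace of the finite map $\ky'\to\ky$ makes $R^1\sigma_*\ko_\ky$ a direct summand of the direct image of $R^1\sigma'_*\ko_{\ky'}$ on $S$.
\end{proof}

Let $\kp\to\ky$ be a holomorphic principal $G_\C$-bundle, and let $(\h(t))_{t\in\Delta}$ be a holomorphic family of subalgebras of constant dimension. Put $H_t=\exp\h(t)$. A \emph{reduction of $\kp$ to $\h$} is a submanifold $\kr\subset\kp$ which has local holomorphic sections over $\ky$ and whose fibre over each point of $Y_t$ is an $H_t$-orbit.

\begin{prop}\label{reduction}
Let $f:\ky\to\Delta$ be a degeneration and $\kp\to\ky$ a holomorphic principal $G_\C$-bundle. After shrinking $\Delta$, there is a reduction $\kr$ of $\kp$ to a family $\h$ such that $\kr|_{Y_t}$ is minimal for every $t\ne0$.
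\end{prop}
\begin{proof}
Among the reductions defined over some neighbourhood of $0\in\Delta$, choose one for which $\dim\h$ is smallest. Let $\mathcal K$ be the kernel of the map of locally free sheaves $\h^*\to\Lambda^2\h^*$ dual to the bracket. Its sections are holomorphic families of characters of the groups $H_t$. Applying them to the transition functions of $\kr$ defines an $\ko_\Delta$-linear map
\[c:\mathcal K\longrightarrow R^1f_*\ko_\ky.\]

We claim that $c$ is injective on the stalk at $0$. Suppose that $c(\chi)=0$ with $\chi\ne0$. By Lemma \ref{torsionfree} we may divide $\chi$ by a power of $t$ and assume $\chi(0)\ne0$. Over a smaller disc there is then a holomorphic function $u$ on $\kr$ satisfying \eqref{additive}. Its zero set is a reduction to the family $\ker\chi$, which contradicts the choice of $\kr$.

On a small punctured disc, the map $\h^*\to\Lambda^2\h^*$ has constant rank and $c$ is injective with locally free cokernel. For $t$ in this punctured disc, the first of the maps
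\[\Hom(H_t,\C)=\mathcal K\otimes\C_t\longrightarrow R^1f_*\ko_\ky\otimes\C_t\longrightarrow H^1(Y_t,\ko_{Y_t})\]
is therefore injective. The second is injective by the long exact sequence of the principal divisor $Y_t$.
\end{proof}

We now prove the theorem in four steps.

\subsubsection*{Step 1: the principal bundle}
Let $\tilde\ky$ be the universal cover of $\ky^*$. It has a map $s:\tilde\ky\to\HH$ with $s(\gamma x)=s(x)+\deg\gamma$, and the fibre $\tilde Y_s$ is the universal cover of $Y_t$. Define a principal $G_\C$-bundle on $\ky^*$ by
\[\kp^*=\Pi\backslash\{(x,g)\in\tilde\ky\times\hat G_\C\mid\deg g=s(x)\}.\]
We extend it to $\ky$ following Deligne \cite{Del70}.

Cover $Y_0$ by finitely many polydiscs $U$ with coordinates $x_0,\dots,x_n$ in which $t=x_0^{m_0}\cdots x_k^{m_k}$, renumbering the components in each chart. On the universal cover of $U^*$ write $x_j=e^{2\pi is_j}$ for $j\le k$, and choose a lift $\iota$ to $\tilde\ky$ with $s\circ\iota=\sum m_js_j$. The translation $s_j\mapsto s_j+1$ corresponds to a meridian $e^{N_j}\in\Pi$ of degree $m_j$, and the $N_j$ commute. Hence
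\[\Big[\iota,\ \exp\Big(\sum_{j\le k}s_jN_j\Big)\Big]\]
is a single-valued section of $\kp^*$ over $U^*$.

Near a point of $Y_0$, two such sections differ by right multiplication with $\exp(\sum b_jN_j)\gamma^{-1}$. Here $\gamma\in\Pi$ accounts for the change of lift, and the functions $2\pi ib_j$ are logarithms of units. These transition functions are holomorphic across $Y_0$, so they define an extension $\kp\to\ky$. Let $\kr$ and $\h$ be given by Proposition \ref{reduction}.

For fixed $s$, the map $(x,g)\mapsto(x,ge^{-sN})$ identifies $\kp|_{Y_t}$ with the flat bundle $\Gamma\backslash(\tilde Y_s\times G_\C)$, up to conjugating the structure group by $e^{sN}$. It turns $\kr|_{Y_t}$ into a minimal reduction to $Q_s=e^{sN}H_te^{-sN}=\exp\q(s)$. Lemma \ref{dimension}, applied at $t=t_\nu$, gives $\dim\h=n$. We also obtain $\Gamma$-equivariant holomorphic maps
\begin{equation}\label{developing}
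F_s:\tilde Y_s\to G_\C/Q_s,\qquad F_s(x)=ge^{-sN}Q_s\quad\text{for }[x,g]\in\kr,
\end{equation}
which depend holomorphically on $s$.

\subsubsection*{Step 2: logarithmic forms}
Choose a Hermitian metric on the logarithmic tangent bundle of $\ky$ along $Y_0$. On $\ky^*$ it is comparable, in each slightly shrunk chart, to the metric for which the forms $dx_j/x_j$ $(j\le k)$ and $dx_j$ $(j>k)$ are orthonormal. All norms below refer to this metric. On $Y_t$ the form $dx_0/x_0$ is a constant combination of the others, and for $j\le k$ the function $\log|x_j|$ ranges over an interval of length $O(y)$. Hence
\begin{equation}\label{volume}
\vol(Y_t)=O(y^n).
\end{equation}

The fibres of $\kr\to\ky$ are contractible, so it has a $C^\infty$ section over all of $\ky$. Write this section over $\ky^*$ as $[x,g(x)]$, where $g:\tilde\ky\to\hat G_\C$ is $\Pi$-equivariant. The form $\vartheta=g^{-1}dg$ descends to $\ky^*$. In a chart we have $g=\exp(\sum s_jN_j)\,h$ with $h:U\to G_\C$ smooth, so
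\begin{equation}\label{theta}
\vartheta=h^{-1}dh+\sum_{j\le k}\Ad(h^{-1})N_j\,\frac{dx_j}{2\pi i\,x_j}.
\end{equation}
In particular $\vartheta$ is bounded.

On a fibre $Y_t$ the form $\vartheta$ takes values in $\g_\C$. For $\alpha\in\Lambda^\bullet\g_\C^*$ let $\alpha[\vartheta]$ be the form on $Y_t$ obtained by substituting $\vartheta$ in $\alpha$. By the Maurer--Cartan equation this substitution commutes with $d$.

Let $\omega(t)$ be a generator of $\Lambda^n\Ann(\h(t))$ depending holomorphically on $t\in\Delta$, and put
\[\Theta_t=\omega(t)[\vartheta].\]
This form does not depend on the section of $\kr$, even locally. Indeed, on $Y_t$ a change of section replaces $\vartheta$ by $\Ad(b^{-1})\vartheta+b^{-1}db$, where $b$ has values in $H_t$. Using local holomorphic sections in \eqref{theta}, we see that the $\Theta_t$ form a holomorphic section $\Theta$ of the line bundle $\Omega^n_{\ky/\Delta}(\log Y_0)$. In other words, in each chart
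\[\Theta=\varphi\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_k}{x_k}\wedge dx_{k+1}\wedge\dots\wedge dx_n\qquad\text{with }\varphi\in\ko(U).\]

\subsubsection*{Step 3: two integrals}
The cover $\tilde Y_s$ defines a classifying map $\kappa_s:Y_t\to\Gamma\backslash G$, up to homotopy. Its degree is independent of $s$, and it is $\pm1$ because this holds for $t=t_\nu$. Let $v\in\Lambda^{2n}\g^*$ be the element with $\int_{Y_t}\kappa_s^*v=1$.

Let $L$ be the derivation of $\Lambda^\bullet\g_\C^*$ given on $1$-forms by $L\alpha=-\alpha\circ\ad N$. It is real and nilpotent, it commutes with $d$, and $Lv=0$.

The map $\phi=ge^{-sN}:\tilde Y_s\to G_\C$ is $\Gamma$-equivariant, so the induced map $Y_t\to\Gamma\backslash G_\C$ is homotopic to $\kappa_s$. Since $\phi^{-1}d\phi=e^{s\ad N}\vartheta$, we have $\alpha[\vartheta]=\phi^*(e^{sL}\alpha)$. Thus for closed $\alpha$ the form $\alpha[\vartheta]$ represents the class $\kappa_s^*[e^{sL}\alpha]$. For $\alpha=v$ this gives
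\begin{equation}\label{one}
\int_{Y_t}v[\vartheta]=1.
\end{equation}

For independent variables $s\in\C$ and $t\in\Delta$, define a real number $p(y,t)$ by
\[p(y,t)\,v=i^{n^2}\,e^{sL}\omega(t)\wedge\overline{e^{sL}\omega(t)}=i^{n^2}\,\big(e^{2iyL}\omega(t)\big)\wedge\overline{\omega(t)}.\]
The second equality follows by applying the automorphism $e^{-\bar sL}$, which fixes $v$. The function $p$ is a polynomial in $y$ whose coefficients are real-analytic in $t$. It is non-zero exactly when $e^{s\ad N}\h(t)$ is a complex structure. Since $\omega(t)$ is closed, for $t=e^{2\pi is}$ we obtain
\begin{equation}\label{two}
i^{n^2}\int_{Y_t}\Theta_t\wedge\overline{\Theta_t}=p(y,t)=p(y,0)+o(1)\qquad(y\to\infty).
\end{equation}

\subsubsection*{Step 4: the lower bound}

\begin{lem}\label{nonvanishing}
There is a component $D_i$ on which $\Theta$ does not vanish identically.
\end{lem}
\begin{proof}
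Otherwise $\varphi$ is divisible by $x_0\cdots x_k$ in every chart, and so $|\Theta_t|=O(|t|^{1/m})$ with $m=\max m_i$. As $\omega(0)\ne0$, we can write $v=\omega(t)\wedge\eta(t)$ with $\eta(t)\in\Lambda^n\g_\C^*$ holomorphic near $t=0$. Then $v[\vartheta]=\Theta_t\wedge\eta(t)[\vartheta]$, and the second factor is bounded. By \eqref{volume} the integral in \eqref{one} is $O(|t|^{1/m}y^n)$. This tends to zero, a contradiction.
\end{proof}

Choose a point of such a component which lies on no other component and at which $\varphi\ne0$. Near this point $t=x_0^{m_0}$, and for small $t$ the fibre $Y_t$ consists of $m_0$ copies of a fixed polydisc in $x_1,\dots,x_n$. So the integral in \eqref{two} is bounded below by a positive constant. It follows that $p(y,e^{2\pi is})$ and $p(y,0)$ are positive for large $y$. This proves (ii), and it shows that $\q(s)$ is a complex structure.

The maps \eqref{developing} now induce $\Phi$. On each fibre $\Phi$ is holomorphic and homotopic to $\kappa_s$. It therefore has degree one and is a modification. This proves (i).

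Let $N$ be central. Then $\q(s)=\h(t)$, and $\h(0)$ is a complex structure by (ii). The maps \eqref{developing} are invariant under the deck transformation $e^N$, so $\Phi$ descends to $\ky^*$. If in addition $N_j=m_jN$ in every chart, a local holomorphic section of $\kr$ has the form $g=e^{sN}h$ with $h$ holomorphic across $Y_0$. Then $F_s(x)=h(x)H_t$ extends across $Y_0$. This proves (iii). \qed

\subsection{Degenerations with bounded volume}

We keep the notation of Section \ref{prooforbit}. Put $D_i^\circ=D_i\setminus\bigcup_{j\ne i}D_j$. Choose tubular neighbourhoods $W_i$ of the $D_i$ compatible with the normal crossings, so that $W_i^*=W_i\setminus Y_0$ is an oriented punctured disc bundle over $D_i^\circ$. The meridian of $D_i$ is then central in $\pi_1(W_i^*)$.

\begin{lem}\label{character}
Suppose that the meridian $e^{N_i}$ of $D_i$ is not central in $\Pi$. Then there is a homomorphism $a_i:\hat G\to\R$ which is integral on $\Pi$, non-zero on $G$, and zero on the image of $\pi_1(W_i^*)$.
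\end{lem}
\begin{proof}
The centraliser of $N_i$ is a proper rational subalgebra of the nilpotent algebra $\hat\g$, so it does not surject onto $\hat\g/[\hat\g,\hat\g]$. Take a non-zero integral linear form on this quotient which kills its image. This form kills $N_i$ and $\hat\g=\g+\R N_i$, so it is non-zero on $\g$.
\end{proof}

\begin{prop}\label{bounded}
Suppose that the polynomial $p(y,0)$ is constant. Then $\Theta$ vanishes on $D_i\cap D_j$ for all $i\ne j$, and the meridian of some component is central in $\Pi$.
\end{prop}
\begin{proof}
By \eqref{two} the $L^2$-norms of the $\Theta_t$ are bounded. Any neighbourhood of a general point of a component of $D_i\cap D_j$ meets $Y_t$ in a set of volume at least $cy$, for some $c>0$ and all large $y$. So $\varphi$ vanishes at such points, which proves the first claim.

Suppose that no meridian is central. Take $a_i$ as in Lemma \ref{character} and extend it to $\hat G_\C$. The constant $p(y,0)=p(0,0)$ is positive, so $\h(0)$ is a complex structure. A non-zero real linear form cannot vanish on it, whence $a_i\wedge\omega(0)\ne0$. For small $t$ we may therefore write
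\[v=a_i\wedge\omega(t)\wedge\eta_i(t)\]
with $\eta_i(t)\in\Lambda^{n-1}\g_\C^*$ holomorphic in $t$.

The closed form $a_i(\vartheta)=d(a_i\circ g)$ has no periods on $W_i^*$. In particular $a_i$ kills the meridians of all components meeting $W_i$, so by \eqref{theta} this form extends smoothly to $W_i$. Thus $a_i(\vartheta)=du_i$ with $u_i$ smooth on $W_i$. The form $\omega(t)\wedge\eta_i(t)$ has degree $2n-1$ and is therefore closed. Hence on $Y_t\cap W_i$
\begin{equation}\label{exact}
v[\vartheta]=d(\Theta_t\wedge\zeta_i),\qquad\zeta_i=u_i\,\eta_i(t)[\vartheta],
\end{equation}
and $\zeta_i$ is bounded near $D_i$.

Let $\ell_i$ be minus the logarithm of the norm of the canonical section of $\ko(D_i)$, for some Hermitian metric. The forms $d\ell_i$ are bounded, and $\sum m_i\ell_i=2\pi y+O(1)$ on $Y_t$. Put $\delta=1/\sum m_i$. Choose a smooth function $\psi:\R\to[0,1]$ equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. For large $y$, at every point of $Y_t$ some $\ell_i$ is at least $2\delta y$. So the functions
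\[\lambda_i=\frac{\psi(\ell_i/y)}{\sum_j\psi(\ell_j/y)}\]
form a partition of unity on $Y_t$. It is subordinate to the $W_i$, and the $d\lambda_i$ are bounded uniformly in $t$.

At a point where only one of the $\ell_j$ is at least $\delta y$, all $\lambda_i$ are locally constant. At any other point two of the coordinates $x_j$ are $O(e^{-\delta y})$, so $|\Theta_t|=O(e^{-\delta y})$ by the first claim. Now \eqref{one}, \eqref{exact}, Stokes' theorem and \eqref{volume} give
\[1=\sum_i\int_{Y_t}\lambda_i\,v[\vartheta]=-\sum_i\int_{Y_t}d\lambda_i\wedge\Theta_t\wedge\zeta_i=O(e^{-\delta y}y^n).\]
This is a contradiction.
\end{proof}

\section{Fundamental groups of families with normal fibres}\label{normal}

In this section $f:\kx\to\Delta$ is proper and flat with connected normal fibres. Then $\kx$ is normal and irreducible. Let $\sigma:\ky\to\kx$ be a resolution whose central fibre has simple normal crossing support. Our aim is to verify the hypothesis of Corollary \ref{contract}.

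Call an open set $U\subset\kx$ \textbf{admissible} if it is Stein and contractible and $U\cap X_0$ is non-empty and connected. By the local conic structure of analytic sets, every point of $X_0$ has a basis of admissible neighbourhoods. By normality, $U^*$ is connected and $U\cap X_0$ is irreducible.

The next lemma is a version of the theorem of Greuel and Steenbrink \cite{GS83} that the Milnor fibre of a normal isolated singularity has first Betti number zero; see also \cite{vS17}. We adapt their proof, since here the singularities need not be isolated and the general fibre may be singular.

\begin{lem}\label{local}
If $U$ is admissible, then $H^1(U^*,\Z)$ is generated by the pull-back of a generator of $H^1(\Delta^*,\Z)$.
\end{lem}
\begin{proof}
Let $a\in H^1(U^*,\Z)$ and $W=\sigma^{-1}(U)$. The class $\sigma^*a$ defines a $\Z$-cover of $W^*$. Cover $W$ by coordinate polydiscs $V_\alpha$ adapted to $Y_0$. Over $V_\alpha^*$ the cover carries a holomorphic function $\phi_\alpha$ on which $1\in\Z$ acts by adding $1$. Namely, take
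\[\phi_\alpha=\frac1{2\pi i}\sum_j a_j\log x_j\]
up to locally constant integers, where $a_j$ is the value of $\sigma^*a$ on the meridian of $\{x_j=0\}$. The differences $\phi_\alpha-\phi_\beta$ are single-valued and extend holomorphically across $Y_0$. They define a class
\[c\in H^1(W,\ko_W)=H^0(U,R^1\sigma_*\ko_\ky),\]
where the equality holds because $U$ is Stein.

The cover is trivial over the preimage of any simply connected open subset of $U^*$, so the section $c$ vanishes on $U^*$. By the Nullstellensatz it is locally killed by a power of $t$. Hence $c=0$ by Lemma \ref{torsionfree}.

After adding holomorphic functions on the $V_\alpha$, the $\phi_\alpha$ therefore glue to a function $\phi$. Then $h=e^{2\pi i\phi}$ is meromorphic on $W$ and invertible on $W^*$, and $dh/2\pi ih$ represents $\sigma^*a$. By normality $h$ is a meromorphic function on $U$ which is invertible on $U^*$. The divisor of $t$ on $U$ is reduced and irreducible, so $h=t^kh_0$ with $k\in\Z$ and $h_0$ a unit on $U$. As $U$ is contractible, $h_0$ has a logarithm. Thus $\sigma^*a$ is represented by $k\,dt/2\pi it$. The lemma follows because $\pi_1(W^*)\to\pi_1(U^*)$ is onto.
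\end{proof}

\begin{prop}\label{retraction}
Suppose that $\ky\to\Delta$ is a degeneration of type $(\g,\Gamma)$ with unipotent monodromy, and that the fibres $X_{t_\nu}$ are modifications of complex nilmanifolds. Then, after shrinking $\Delta$, the map $\Gamma\to\pi_1(\kx)$ has a left inverse.
\end{prop}
\begin{proof}
By Thom's first isotopy lemma we may assume that $\kx^*\to\Delta^*$ is a topological fibre bundle. We may also assume that $Y_t\to X_t$ is a modification for $t\ne0$. For $t=t_\nu$ this map is bijective on fundamental groups, by Lemma \ref{modif}. Hence $\pi_1(\kx^*)=\pi_1(\ky^*)=\Pi$. This group is finitely generated, torsion-free and nilpotent.

Let $U$ be admissible and let $\Pi_U$ be the image of $\pi_1(U^*)$ in $\Pi$. It contains an element of degree one, because $f$ is smooth at a general point of $U\cap X_0$. By Lemma \ref{local} its first Betti number is one. Its Malcev Lie algebra is therefore generated by one element, so $\Pi_U$ is infinite cyclic. Thus $\deg:\Pi_U\to\Z$ is an isomorphism.

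So for each $x\in U^*$ there is exactly one element $\tau_U(x)\in\pi_1(\kx^*,x)$ of degree one which is represented by a loop in $U^*$. It is invariant under transport along paths in $U^*$, and it does not change if $U$ is replaced by a larger admissible set.

By compactness we can cover $X_0$ by finitely many admissible sets, so small that any two which meet lie in a common admissible set. The $\tau_U$ then agree on overlaps. They define a section of the local system $x\mapsto\pi_1(\kx^*,x)$ over the preimage of a smaller punctured disc. This preimage still has fundamental group $\Pi$, which acts on the local system by conjugation. Hence the section is a central element $\tau\in\Pi$ of degree one, and $\Pi=\Gamma\times\langle\tau\rangle$.

The $\Gamma$-cover of $\kx^*$ defined by $\Pi\to\Pi/\langle\tau\rangle=\Gamma$ is trivial over $U^*$ for all sufficiently small admissible $U$. Since $X_0$ disconnects no connected open subset of $\kx$, the trivial extensions over these sets $U$ glue to a $\Gamma$-cover of $\kx$. This cover gives the left inverse.
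\end{proof}

\section{Applications}\label{appl}

\subsection{The Main Theorem}

\begin{theo}\label{main}
Let $f:\kx\to B$ be a proper flat holomorphic map with normal fibres, where $B$ is a connected complex space.
\begin{enumerate}
\item If one fibre is a complex nilmanifold of type $(\g,\Gamma)$, then $f$ is smooth and every fibre is a complex nilmanifold of type $(\g,\Gamma)$.
\item If one fibre is a modification of a complex nilmanifold of type $(\g,\Gamma)$, then so is every fibre.
\end{enumerate}
\end{theo}

\begin{proof}
As in \cite{Rol09a}, we use the following lemma of Catanese \cite[Lemma 2.8]{Cat04}. Let $B'$ be a non-empty open subset of a connected complex space $B$. Suppose that every holomorphic map $\Delta\to B$ which sends a sequence $t_\nu\to0$ into $B'$ also sends $0$ into $B'$. Then $B'=B$.

By Corollary \ref{open} we may thus assume that $B=\Delta$ and that the fibres $X_{t_\nu}$ have the property in question, for a sequence $t_\nu\to0$ in $\Delta^*$. We have to show that $X_0$ has it too.

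The space $\kx$ is normal, and by Stein factorisation all fibres are connected, hence irreducible. After shrinking $\Delta$, a suitable resolution $\ky\to\kx$ is a degeneration of type $(\g,\Gamma)$. A finite base change preserves the hypotheses and does not change $X_0$. After making one, and resolving the pull-back of $\ky$ along its central fibre, we may assume that the monodromy is unipotent. Proposition \ref{retraction} and Corollary \ref{contract} now give a modification
\[\Psi:\kx\longrightarrow\km\]
of a smooth family of complex nilmanifolds of type $(\g,\Gamma)$.

The map $\Psi$ is an isomorphism over the complement of a subset of codimension at least two in $\km$. So it is an isomorphism over a general point of each fibre $M_t$. Since $X_t$ is irreducible, $X_t\to M_t$ is a modification for all $t$, including $t=0$. This proves (ii).

In case (i) the modifications $X_{t_\nu}\to M_{t_\nu}$ are isomorphisms, so the exceptional set of $\Psi$ misses the fibres $X_{t_\nu}$. By properness each of its components lies in a single fibre. The exceptional set of a modification of a manifold has pure codimension one \cite{GR55}, so such a component would be a whole fibre $X_t$. This is impossible, since $X_t\to M_t$ is bimeromorphic. Hence $\Psi$ is an isomorphism and $X_0\cong M_0$. Finally, a flat map with smooth fibres is smooth.
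\end{proof}

For smooth families we obtain the following.

\begin{cor}
Every deformation in the large of a complex nilmanifold is a complex nilmanifold of the same type. For compact complex manifolds, being bimeromorphic to a complex nilmanifold of a given type is invariant under deformation in the large.
\end{cor}

So the example asked for in \cite{Rol09a} does not exist. The corollary covers in particular the Lie algebra $\h_7$, which was left open there in complex dimension three.

\subsection{Good reduction}

\begin{theo}\label{good}
Let $f:\kx\to\Delta$ be a proper holomorphic map whose restriction $\kx^*\to\Delta^*$ is a smooth family of $n$-dimensional complex nilmanifolds $X_t$ of type $(\g,\Gamma)$.
\begin{enumerate}
\item $\kx^*$ has good reduction if and only if its monodromy in $\Out(\Gamma)$ is trivial.
\item $\kx^*$ has good reduction after a finite base change if and only if its monodromy on $H^n(X_t,\Q)$ has finite order.
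\item Suppose that $\kx$ is a connected manifold and $X_0$ is a reduced simple normal crossing divisor. Then $\kx^*$ has good reduction if and only if some component of $X_0$ carries a non-zero holomorphic $n$-form.
\item Suppose that $\kx$ is normal and connected. Then $\kx$ is a modification, over $\Delta$, of a smooth family of complex nilmanifolds if and only if $\pi_1(X_t)\to\pi_1(\kx)$ is bijective for $t\ne0$.
\end{enumerate}
\end{theo}

\begin{proof}
Resolving the closure of $\kx^*$ along the central fibre gives a degeneration $\ky$ of type $(\g,\Gamma)$ with $\ky^*=\kx^*$. In this situation the fibrewise modifications of Theorem \ref{orbit} are isomorphisms. Shrinking $\Delta$ is harmless, since an extension over a smaller disc can be glued to $\kx^*$.

(i) The condition is clearly necessary. If the monodromy is trivial, we can choose $e^N$ central in $\Pi$. Theorem \ref{orbit}(iii) then identifies $\kx^*$ with the restriction of $\km_\h$.

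(ii) Again the condition is necessary. Conversely, after a base change the monodromy is unipotent and acts trivially on $H^n(X_t,\C)=H^n(\g_\C)$. It acts there by $e^{\pm L}$ with $L$ nilpotent, so $L$ acts as zero. The number $p(y,0)$ depends only on the cohomology classes of $e^{2iyL}\omega(0)$ and $\omega(0)$, so it is independent of $y$. By Proposition \ref{bounded}, $\Pi$ has a central element of positive degree. Hence the monodromy has finite order in $\Out(\Gamma)$, and (i) applies after a further base change.

(iii) Here we take $\ky=\kx$. All $m_i$ equal one, so the monodromy is unipotent.

Suppose that $\kx^*$ has good reduction. We may choose $N$ central, so that $L=0$ and $p(y,0)$ is constant. By Lemma \ref{nonvanishing}, $\Theta$ restricts to a non-zero $n$-form on some $D_i$, with at most simple poles along the other components. By Proposition \ref{bounded} this form has no poles.

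Conversely, let $\beta\ne0$ be a holomorphic $n$-form on $D_i$. It pulls back to zero on each component of the normal crossing divisor $D_i\setminus D_i^\circ$, so its class restricts to zero on this divisor. Hence the class is represented by a closed form $\beta'$ with compact support in $D_i^\circ$, and
\[\int_{D_i}\beta'\wedge\bar\beta'=\int_{D_i}\beta\wedge\bar\beta\ne0.\]
As $f$ is a submersion along $D_i^\circ$, a neighbourhood of the support of $\beta'$ is diffeomorphic to an open subset of $X_t\cap W_i$ for small $t\ne0$. By Poincar\'e duality, the intersection form of $X_t$ is non-zero on the image of $H_n(X_t\cap W_i,\C)$.

Suppose that the meridian of $D_i$ is not central. The homomorphism $a_i$ of Lemma \ref{character} defines a differentiable fibre bundle $X_t=\Gamma\backslash G\to\R/\Z$, whose projection is null-homotopic on $X_t\cap W_i$. So every cycle in $X_t\cap W_i$ can be deformed in $X_t$ into any prescribed fibre of this bundle. Two such cycles then have intersection number zero, a contradiction. The meridian is therefore a central element of degree one, and (i) applies.

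(iv) The condition is sufficient by Corollary \ref{contract} and necessary by Lemma \ref{modif}.
\end{proof}

\begin{rem}\label{converse}
Not every nilpotent orbit of complex structures comes from a degeneration. Let $E$ be an elliptic curve, and consider the flat bundle over $\Delta^*$ with fibre $E\times E$ and monodromy $(z,w)\mapsto(z,w+z)$. Its complex structure is constant and preserved by $\ad N$, so it is a nilpotent orbit with $L\omega=0$. If the family had a proper extension over $\Delta$, Proposition \ref{bounded} would show that the monodromy has finite order, which is false. We leave open the problem of deciding exactly which nilpotent orbits occur.
\end{rem}

\end{document}
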